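\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\bO}{\overline{\mathbb O}}
\newcommand{\mg}{\mathfrak g}
\newcommand{\mh}{\mathfrak h}
\newcommand{\mn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\mq}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bW}{\mathbf W}
\newcommand{\hH}{\widehat H}
\newcommand{\tU}{\widetilde U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
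\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\title[$W$-algebras and arbitrary simple modules]{\bf Finite $W$-algebras and tensor products of arbitrary simple $\mg$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an arbitrary simple module over a complex semisimple Lie algebra $\mg$, and let $e$ lie in the nilpotent orbit attached to its annihilator. We prove that the subquotients of the modules $E\otimes L$ with $\dim E<\infty$, taken modulo the modules attached to smaller orbits, form a category equivalent to a category of equivariant finite-dimensional modules over the finite $W$-algebra $W(\mg,e)$. The proof uses a tensor product decomposition of module categories which holds for every $e$. As applications, we show that $E\otimes L$ always has an essential socle, we determine the rough structure of all generalized Verma modules, and we describe the simple modules over Lie superalgebras with even part $\mg$ in terms of those over $\mg$. We also list all $e$ for which the finite-dimensional $W(\mg,e)$-modules are completely reducible.
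\end{abstract}

\maketitle
\noindent{{\bf Keywords:} Finite $W$-algebra, Harish-Chandra bimodule, generalized Verma module, complete reducibility}
\vspace{2mm}

\noindent{{\bf Math. Subj. Class.} 2020: 17B08, 17B10, 17B35, 18M20}

\section{Introduction}

Finite $W$-algebras go back to Kostant's work on Whittaker modules \cite{K}. Premet \cite{Pr1} attached such an algebra $W=W(\mg,e)$ to every nilpotent element $e$ of a complex semisimple Lie algebra $\mg$. By Skryabin's theorem (see the Appendix in \cite{Pr1}), $W$-modules are the same as generalized Whittaker $\mg$-modules. Losev \cite{L1,L2} related the finite-dimensional ones to primitive ideals and Harish-Chandra bimodules of $U=U(\mg)$.

Finite-dimensional $W$-modules also govern some $\mg$-modules which are far from being Whittaker modules. For $\mg=\mathfrak{sp}_{2n}$ and $e$ minimal, Liu and Li \cite{LL} wrote a localization of $U$ as the tensor product of $W$ and a localized Weyl algebra. They deduced that blocks of cuspidal weight modules are equivalent to blocks of finite-dimensional $W$-modules. Both categories were known to be semisimple, by \cite{BKLM} and \cite{Pr2} respectively. For related decompositions with $e$ minimal in other types, see \cite{Pr2,Pe1,Li}.

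Such a factorization of algebras cannot exist for all $e$. For principal $e$ it would give the Gelfand--Kirillov conjecture, which fails for instance in types $D$ and $E$ \cite{Pr4}. In this paper we show that a decomposition does hold for all $e$ on the level of module categories, see Theorem \ref{decomposition}. It gives an equivalence for every simple $\mg$-module, with no finiteness assumption.

Let $\OO$ be the orbit of $e$. For a finitely generated $\mg$-module $M$, let $\Var M\subseteq\mg^*\cong\mg$ be the zero set of $\mathrm{gr}\Ann M$. If $M$ is simple, this is the closure of a nilpotent orbit \cite{Jo}. We call $M$ \emph{small} if $\Var M\subseteq\bO\setminus\OO$. Let $\cM$ be the category of modules with $\Var M\subseteq\bO$, modulo the Serre subcategory of small modules. Let $Q$ be the reductive centralizer of $e$ in the simply connected group of $\mg$. The letter $E$ always denotes a finite-dimensional $\mg$-module, and $E\circledast-$ is the corresponding translation functor on $W$-modules. Our main result is the following theorem.

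\begin{theorem}\label{main}
Let $L$ be any simple $\mg$-module with $\Var L=\bO$. There are a subgroup $H\subseteq Q$ of finite index, a central extension $\hH$ of $H$ by $\C^\times$, and a simple $\hH$-equivariant finite-dimensional $W$-module $V_L$, such that the following categories are equivalent:
\begin{enumerate}
\item the category $\langle L\rangle$ of subquotients in $\cM$ of the modules $E\otimes L$;
\item the category $\langle V_L\rangle^{\hH}$ of equivariant subquotients of the modules $E\circledast V_L$.
\end{enumerate}
The equivalence takes $L$ to $V_L$ and $E\otimes-$ to $E\circledast-$.
\end{theorem}

One has to pass to a quotient category, because $E\otimes L$ can have infinite length \cite{St}. The theorem gives no information on small subquotients, and we do not claim that $\langle L\rangle$ is closed under extensions. It nevertheless has the following consequences for actual modules.
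\begin{itemize}
\item Every nonzero submodule of $E\otimes L$ contains a simple submodule, see Corollary \ref{socle}. This was proved in type $A$ by Chen, Coulembier and Mazorchuk \cite{CCM}. It was proved for holonomic $L$ by Mackaay, Mazorchuk and Miemietz \cite{MMM}, who left the general case open.
\item The rough multiplicities of a generalized Verma module induced from $L$ are determined by category $\mathcal O$ and by $V_L$, and its simplicity depends only on the annihilator of the inducing module, see Theorem \ref{verma}. Results of this kind were known for minimal annihilators \cite{MiS,KM} and in type $A$ \cite{MS}.
\item The simple modules over a Lie superalgebra with even part $\mg$ are parametrized by classes of simple $\mg$-modules together with finite-dimensional data, see Theorem \ref{super}. For earlier cases, see \cite{ChM,CCM}.
\end{itemize}

Our second result decides when the semisimplicity observed for $\mathfrak{sp}_{2n}$ occurs. It is the analogue of Weyl's theorem for finite $W$-algebras.

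\begin{theorem}\label{weyl}
Let $\mg$ be simple and $e\neq0$. All finite-dimensional $W(\mg,e)$-modules are completely reducible if and only if the partition or Bala--Carter label of $e$ occurs in the following list.
$$\begin{array}{l|l}
\mathfrak{so}_{2n+1} & (2^{2b},1^{2n+1-4b}),\ \ 1\leq b\leq n/2\\
\mathfrak{sp}_{2n} & (2,1^{2n-2}),\ \ n\geq2\\
\mathfrak{so}_{2n} & (3,2^{2b-2},1^{2n+1-4b}),\ \ 2\leq b\leq n/2\\
G_2 & A_1,\ \tilde A_1\\
F_4 & A_1,\ A_2+\tilde A_1,\ \tilde A_2+A_1\\
E_6 & 3A_1,\ 2A_2+A_1\\
E_7 & (3A_1)',\ 4A_1,\ 2A_2+A_1\\
E_8 & 3A_1,\ 4A_1,\ 2A_2+A_1,\ 2A_2+2A_1,\ 2A_3,\ A_4+A_3,\ A_5+A_1
\end{array}$$
For these orbits, $E\otimes L$ is completely reducible for every simple $\mg$-module $L$ with $\Var L=\bO$.
\end{theorem}

For minimal orbits, the first assertion is due to Premet \cite{Pr2} and Petukhov \cite{Pe2}.

\section{Preliminaries on Harish-Chandra bimodules and the finite $W$-algebra}

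In this section, we set up the quotient categories, recall Losev's functor and derive a duality from it. Modules over $\mg$ are assumed to be finitely generated, and $Z$ denotes the center of $U$.

\subsection{Small modules}

A Harish-Chandra bimodule is a finitely generated $U$-bimodule with locally finite adjoint action. Equivalently, it is a quotient of some $E\otimes U$, where $(E\otimes U)\otimes_UM=E\otimes M$. We refer to \cite{BG} and \cite{Ja} for the standard facts. Such a bimodule $X$ is finitely generated on either side, and both of its annihilators define the variety $\Var X$. Moreover
$$\Var(X\otimes_UM)\subseteq\Var X\cap\Var M$$
for every $\mg$-module $M$. Let $\cH$ be the category of Harish-Chandra bimodules with $\Var X\subseteq\bO$, modulo the small ones.

If $X$ or $M$ is small, then so is $\Tor_1^U(X,M)$. Indeed, this module is killed by the left annihilator of $X$, and it embeds in $X'\otimes_UM$, where $X=(E\otimes U)/X'$. Hence $\otimes_U$ descends to associative, right exact functors $\cH\times\cH\to\cH$ and $\cH\times\cM\to\cM$. Likewise, every Harish-Chandra bimodule acts on $\cH$ and on $\cM$. All objects of $\cM$ are Noetherian.

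\begin{lemma}\label{small}
Let $M$ be a $\mg$-module with $\Var M\subseteq\bO$.
\begin{enumerate}
\item There is a smallest submodule $M^\circ$ such that $M/M^\circ$ is small.
\item If $M$ is simple in $\cM$ and has no nonzero small submodule, then $M^\circ$ is a simple module. So every simple object of $\cM$ is represented by a simple module.
\item Let $L,L'$ be simple modules with variety $\bO$. Then $E\otimes L$ has no nonzero small submodule or quotient, and
$$\Hom_\cM(E\otimes L,E'\otimes L')=\Hom_U(E\otimes L,E'\otimes L').$$
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Var M$ consists of nilpotent elements, $Z\cap\Ann M$ has finite codimension in $Z$. So the bimodule $U/\Ann M$ has finite length, and there is a smallest ideal $I\supseteq\Ann M$ with $U/I$ small. Then $M^\circ=IM$ satisfies (1), and (2) follows. The functors $E\otimes-$ and $E^*\otimes-$ are biadjoint and preserve small modules. This gives (3).
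\end{proof}

\begin{lemma}\label{closed}
Let $F$ be an exact, fully faithful functor of abelian categories which takes simple objects to simple objects. If all objects of the source have finite length, then the essential image of $F$ is closed under subquotients.
\end{lemma}

\begin{proof}
A nonzero subobject $N\subseteq FX$ contains a simple object of the form $FS$. The inclusion $FS\to FX$ comes from an inclusion $S\to X$. Now apply induction on the length to $N/FS\subseteq F(X/S)$.
\end{proof}

\subsection{Losev's functor}

Include $e$ in an $\mathfrak{sl}_2$-triple, and take $Q$ to be the centralizer of this triple. The reductive group $Q$ acts on $W$ by automorphisms. Its Lie algebra $\mq$ embeds equivariantly in $W$, and the differential of the action is the adjoint action of $\mq$. An \emph{equivariant} $W$-bimodule is a bimodule with a compatible rational $Q$-action whose differential is the adjoint action of $\mq$. Let $\cB$ be the category of finite-dimensional equivariant bimodules.

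The following is contained in Theorems 1.2.2 and 1.3.1 and Section 3.4 of \cite{L2}.

\begin{theorem}[Losev]\label{losev}
There is an exact monoidal functor $X\mapsto X_\dagger$ from Harish-Chandra bimodules to equivariant $W$-bimodules, with $U_\dagger=W$, which has the following properties.
\begin{enumerate}
\item It induces a fully faithful functor $\cH\to\cB$ whose essential image is closed under subquotients.
\item The map $J\mapsto J_\dagger$ is a bijection from the primitive ideals with $\Var U/J=\bO$ to the maximal $Q$-stable ideals of finite codimension in $W$.
\end{enumerate}
\end{theorem}

Thus $W/J_\dagger$ is semisimple, and its simple modules form one $Q$-orbit. We say that these modules \emph{belong to} $J$. For a $W$-module $N$, we put
$$E\circledast N=(E\otimes U)_\dagger\otimes_WN.$$
This functor is exact and preserves finite-dimensional modules, because $E\otimes U$ has the two-sided dual $E^*\otimes U$.

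We write $\Hom_{-U}$ for homomorphisms of right modules. The next lemma is known, compare \cite{LO}.

\begin{lemma}\label{inthom}
If $X,Y$ are Harish-Chandra bimodules, then so is $\Hom_{-U}(X,Y)$. Its variety lies in $\Var Y$, and
$$\Hom_{-U}(X,Y)_\dagger\cong\Hom_{-W}(X_\dagger,Y_\dagger).$$
\end{lemma}

\begin{proof}
For $X=E\otimes U$ we have $\Hom_{-U}(X,Y)=Y\otimes_U(E^*\otimes U)$. For general $X$ we get a subbimodule of such a bimodule. The evaluation map gives a natural morphism from the left side of the formula to the right side. It is bijective for $X=E\otimes U$, since monoidal functors preserve duals. Both sides are left exact in $X$, so it is always bijective.
\end{proof}

\subsection{Algebras in $\cH$}

An \emph{algebra in} $\cH$ is an object $B$ with an associative product $B\otimes_UB\to B$ and a unit $U\to B$, both taken modulo small bimodules. Any morphism from $U$ to an object of $\cH$ factors through a quotient of $U$ lying in $\cH$, so Theorem \ref{losev} applies to such morphisms too. Hence an algebra structure on $B$ is the same as one on $B_\dagger$.

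We denote by $\cH_B$ and ${}_B\cH_B$ the categories of right $B$-modules and of $B$-bimodules in $\cH$. We denote by ${}_B\cM$ the category of left $B$-modules in $\cM$. These categories are abelian, with exact forgetful functors.

Call $B$ \emph{simple} if $B_\dagger\neq0$ has no nontrivial $Q$-stable ideal. Then $B_\dagger$ is a product of matrix algebras which are permuted transitively by $Q$. Since $Q$ is reductive, the category ${}_B\cH_B$ is then semisimple. For example, $A=U/J$ is a simple algebra for $J$ as in Theorem \ref{losev}(2). In that case ${}_A\cM$ is the full subcategory of $\cM$ represented by $A$-modules.

\begin{lemma}\label{dual}
Let $B$ be a simple algebra in $\cH$ and $X\in\cH_B$. There is a left $B$-module $X^\vee$ in $\cH$ with $X^\vee_\dagger=\Hom_{-B_\dagger}(X_\dagger,B_\dagger)$, and there are natural isomorphisms
\begin{equation}\label{adj}
\Hom_\cM(M',X\otimes_BM)\cong\Hom_{{}_B\cM}(X^\vee\otimes_UM',M).
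\end{equation}
The same adjunction holds for bimodules in place of $M,M'$. The functor $\otimes_B:\cH_B\times{}_B\cM\to\cM$ is exact in each variable.
\end{lemma}

\begin{proof}
The bimodule $\Hom_{-B_\dagger}(X_\dagger,B_\dagger)$ is a subobject of $\Hom_{-W}(X_\dagger,B_\dagger)$. So $X^\vee$ exists by Lemma \ref{inthom} and Theorem \ref{losev}. As $B_\dagger$ is semisimple, $X\mapsto X^\vee$ is exact and $X_\dagger$ is projective over $B_\dagger$. We therefore have coevaluation and evaluation maps
$$W\to X_\dagger\otimes_{B_\dagger}X^\vee_\dagger,\qquad X^\vee_\dagger\otimes_WX_\dagger\to B_\dagger$$
which satisfy the triangle identities. By Theorem \ref{losev} they lift to morphisms $U\to X\otimes_BX^\vee$ and $X^\vee\otimes_UX\to B$ with the same identities. This gives the adjunctions.

The right side of (\ref{adj}) is left exact in $X$ and in $M$. Hence so is $X\otimes_BM$, and this functor is also right exact.
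\end{proof}

\subsection{Equivariant modules}\label{equivariant}

Let $B$ be a simple algebra in $\cH$, and let $V$ be a simple $B_\dagger$-module. Let $H\subseteq Q$ be the stabilizer of its isomorphism class, so that $Q^\circ\subseteq H$. Put
$$\hH=\{(h,g)\in H\times GL(V)\mid g\,b_V\,g^{-1}=(hb)_V\ \text{for all}\ b\in B_\dagger\}.$$
This is a central extension of $H$ by $\C^\times$. Its Lie algebra contains $\mq$ through $\xi\mapsto(\xi,\xi_V)$.

An $\hH$-\emph{equivariant} module is a finite-dimensional $W$-module with a compatible rational $\hH$-action, such that $\C^\times$ acts by scalar multiplication and the two actions of $\mq$ agree. For two such modules, the finite group $H/Q^\circ$ acts on $\Hom_W(N,N')$, and the morphisms are its invariants. Let $\langle V\rangle^{\hH}$ be the category of equivariant subquotients of the modules $E\circledast V$.

\begin{lemma}\label{psi}
The functor $\Psi:X\mapsto X_\dagger\otimes_{B_\dagger}V$ is an equivalence $\cH_B\to\langle V\rangle^{\hH}$. It satisfies $\Psi(Y\otimes_UX)\cong Y_\dagger\otimes_W\Psi X$ for all Harish-Chandra bimodules $Y$.
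\end{lemma}

\begin{proof}
Multiplication on the right by the central idempotent of $V$ identifies right $B_\dagger$-modules in $\cB$ with $H$-equivariant $(W,\End V)$-bimodules. The inverse is $\Ind_H^Q$. By Morita equivalence, these bimodules are the same as $\hH$-equivariant $W$-modules. So Theorem \ref{losev} shows that $\Psi$ is exact and fully faithful, with image closed under subquotients.

Each $X\in\cH_B$ is a quotient of $X\otimes_UB$, hence of some $E\otimes B$. Since $\Psi(E\otimes B)=E\circledast V$, the image is $\langle V\rangle^{\hH}$. The last assertion holds because Losev's functor is monoidal.
\end{proof}

\section{Tensor product decomposition for an arbitrary nilpotent element}

In this section, we construct an algebra $D$ which takes over the role of the Weyl algebra, and we split off the finite-dimensional $W$-modules as a tensor factor.

Fix a primitive ideal $J$ with $\Var U/J=\bO$ and a simple $W$-module $V$ belonging to $J$. Put $A=U/J$. Let $\langle V\rangle$ be the category of all subquotients of the $W$-modules $E\circledast V$, with no equivariant structure.

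\subsection{The algebra $D$ and the group $\Gamma$}

The group $Q^\circ$ acts on $\End V=W/\Ann V$, so $R=\Ind_{Q^\circ}^Q\End V$ is an algebra in $\cB$. The image of $\cH$ in $\cB$ is closed under finite sums, quotients and tensor products. Hence $R$ has a largest subobject lying in this image, and that subobject is a subalgebra containing $A_\dagger$. Let $D$ be the corresponding algebra in $\cH$.

As an algebra, $R$ is the product of the endomorphism algebras of the twists of $V$ by representatives of $Q/Q^\circ$. The subalgebra $A_\dagger$ maps onto each factor, and hence so does $D_\dagger$. Therefore $D_\dagger$ is semisimple, and its simple modules are the twists of the $D_\dagger$-module $V$. So $D$ is a simple algebra, and Subsection \ref{equivariant} applies to $(D,V)$. We write $H_0$ for the resulting subgroup of $Q$.

\begin{lemma}\label{forget}
The functor $\Psi_0:X\mapsto X_\dagger\otimes_{D_\dagger}V$ is an equivalence $\cH_D\to\langle V\rangle$.
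\end{lemma}

\begin{proof}
Let $Y\in\cH$. A $W$-homomorphism $Y_\dagger\otimes_WV\to V$ is a bimodule map $Y_\dagger\to\End V$. Such a map is automatically $Q^\circ$-equivariant, so it comes from a morphism $Y_\dagger\to R$ in $\cB$. By the definition of $D$, the image lies in $D_\dagger$. The projection $D_\dagger\to\End V$ is $H_0$-equivariant. Hence every $W$-homomorphism $Y_\dagger\otimes_WV\to V$ is $H_0$-invariant.

For $X,X'\in\cH_D$, put $Y=X'^\vee\otimes_UX$. Duality gives $H_0$-equivariant maps
$$\Hom_W(\Psi_0X,\Psi_0X')\cong\Hom_{D_\dagger}(Y_\dagger\otimes_{D_\dagger}V,V)\hookrightarrow\Hom_W(Y_\dagger\otimes_WV,V).$$
So $H_0$ acts trivially on the first space, and $\Psi_0$ is fully faithful by Lemma \ref{psi}.

Let $X$ be simple. The socle of the $W$-module $\Psi_0X$ is an equivariant submodule, so $\Psi_0X$ is semisimple. Its endomorphism algebra is $\C$, so it is simple. Now apply Lemma \ref{closed}.
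\end{proof}

\begin{lemma}\label{gamma}
Every simple object of ${}_D\cH_D$ is invertible with respect to $\otimes_D$. The isomorphism classes of these objects form a finite group $\Gamma$, which embeds in $N_Q(H_0)/H_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{forget}, $\Psi_0$ identifies ${}_D\cH_D$ with the category of $D_\dagger$-modules whose underlying $W$-module lies in $\langle V\rangle$. This category is closed under submodules. So if $P\in{}_D\cH_D$ is simple, then $P_\dagger\otimes_{D_\dagger}V$ is a simple $D_\dagger$-module, and it determines $P$.

By equivariance, $P_\dagger\otimes_{D_\dagger}-$ takes every simple $D_\dagger$-module to a simple one. It induces a $Q$-equivariant self-map of the finite set $Q/H_0$ of simple modules. Such a map is bijective. Hence $P_\dagger$ is an invertible bimodule, and $P^\vee$ is inverse to $P$. We obtain an embedding of $\Gamma$ in $\mathrm{Aut}_Q(Q/H_0)\cong N_Q(H_0)/H_0$.
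\end{proof}

\subsection{The decomposition}

Put $\cD={}_D\cM$. For $N\in\langle V\rangle$, let $X_N\in\cH_D$ be the object with $\Psi_0X_N=N$. For $\gamma\in\Gamma$, let $P_\gamma$ be the corresponding bimodule. For $M\in\cD$, define
$$N\boxtimes M=X_N\otimes_DM,\qquad \gamma M=P_\gamma\otimes_DM,\qquad N\gamma=\Psi_0(X_N\otimes_DP_\gamma).$$
Thus $N\boxtimes M\in\cM$, and each $\gamma$ gives autoequivalences of $\cD$ and of $\langle V\rangle$.

\begin{theorem}\label{decomposition}
The functor $\boxtimes:\langle V\rangle\times\cD\to\cM$ has the following properties.
\begin{enumerate}
\item It is exact in each variable, and $Y\otimes_U(N\boxtimes M)\cong(Y_\dagger\otimes_WN)\boxtimes M$ for every Harish-Chandra bimodule $Y$.
\item We have
$$\Hom_\cM(N\boxtimes M,N'\boxtimes M')\cong\bigoplus_{\gamma\in\Gamma}\Hom_W(N,N'\gamma)\otimes\Hom_\cD(\gamma M,M').$$
\item If $N$ and $M$ are simple, then $N\boxtimes M$ is semisimple of finite length.
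\item Every $A$-module $L$ is, in $\cM$, a direct summand of some $V\boxtimes M$. If $L$ is simple with annihilator $J$, then $M$ can be chosen simple.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) This follows from Lemmas \ref{dual} and \ref{forget}.

(2) Put $X=X_N$ and $X'=X_{N'}$. By (\ref{adj}), the left side is
$$\Hom_\cD\big((X'^\vee\otimes_UX)\otimes_DM,M'\big).$$
The $D$-bimodule $X'^\vee\otimes_UX$ is semisimple. The multiplicity space of $P_\gamma$ in it is dual to
$$\Hom_{{}_D\cH_D}(X'^\vee\otimes_UX,P_\gamma)\cong\Hom_{\cH_D}(X,X'\otimes_DP_\gamma)\cong\Hom_W(N,N'\gamma).$$
This gives the formula.

(3) Let $N$ belong to the primitive ideal $J'$, and put $A'=U/J'$ and $X=X_N$. As a left $W$-module, $X_\dagger$ is a sum of twists of $N$. So $X$ is a left $A'$-module, $X^\vee$ is a right $A'$-module, and $N\boxtimes M\in{}_{A'}\cM$. Consider the functors
$$F=X^\vee\otimes_{A'}-:{}_{A'}\cM\to\cD,\qquad F'=X\otimes_D-:\cD\to{}_{A'}\cM.$$
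By Lemma \ref{dual} applied to $A'$, the functor $F$ is exact.

The coevaluation $A'\to X\otimes_DX^\vee$ is a nonzero morphism from a simple object of the semisimple category ${}_{A'}\cH_{A'}$. So it splits, and there are natural transformations $\iota:\mathrm{Id}\to F'F$ and $p:F'F\to\mathrm{Id}$ with $p\iota=1$.

By Lemma \ref{gamma}, the object $F(N\boxtimes M)=(X^\vee\otimes_UX)\otimes_DM$ is a finite direct sum of simple objects $\gamma M$. Let $i:K\to N\boxtimes M$ be any subobject. Then $Fi$ is a monomorphism into a semisimple object, so it has a left inverse $r$. We get
$$p\circ F'r\circ\iota\circ i=p\circ F'(r\circ Fi)\circ\iota=1_K.$$
Thus every subobject of $N\boxtimes M$ is a direct summand. Being Noetherian, $N\boxtimes M$ is a finite direct sum of simple objects.

(4) We have $X_V=D$, so $V\boxtimes M$ is the object of $\cM$ underlying $M$. The unit $A\to D$ splits in ${}_A\cH_A$. Hence $L$ is a direct summand of $D\otimes_UL$.

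Now let $L$ be simple with annihilator $J$. The nonzero Noetherian object $D\otimes_UL$ of $\cD$ has a simple quotient $M$. The adjoint morphism $L\to V\boxtimes M$ is nonzero, and it splits by (3).
\end{proof}

\begin{example}\rm
Let $\mg=\mathfrak{sp}_{2n}$, and let $J$ be the kernel of the usual homomorphism from $U$ to the Weyl algebra $D_n$. Then $e$ is minimal, $\dim V=1$ and $|Q/Q^\circ|=2$. The algebra $(D_n)_\dagger$ is two-dimensional and has no nontrivial $Q$-stable ideal, so it equals $R$. Hence $D=D_n$ and $\Gamma=\Z/2\Z$. In this case the two factors in Theorem \ref{decomposition} are modules over $W$ and over the Weyl algebra, as in \cite{LL}.
\end{example}

\begin{remark}\rm
The use of fusion categories to study the semisimple part of $\cH$ is due to Losev and Ostrik \cite{LO}. Lemma \ref{gamma} is a concrete form of the fact that a fusion subcategory of a group-theoretical category is group-theoretical \cite{ENO}. Part (3) of the theorem is an argument in the style of Clifford theory. Its point is that it needs only the Noetherian property, and no finite length or holonomicity.
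\end{remark}

\section{Equivalence between $\langle L\rangle$ and finite-dimensional modules over $W(\mg,e)$}

In this section, we use Theorem \ref{decomposition} to prove Theorem \ref{main}, and then give three applications. Let $L$ be a simple $\mg$-module with $\Var L=\bO$. Put $J=\Ann L$ and $A=U/J$.

\subsection{The equivalence}

Let $\cL(M,M')$ denote the bimodule of $\mathrm{ad}\,\mg$-finite linear maps $M\to M'$. As in \cite{MiS,KM,MS,MMM}, we compare $L$ with the ring $B=\cL(L,L)$.

\begin{lemma}\label{B}
The ring $B$ is a Harish-Chandra bimodule and a simple algebra in $\cH$. For $X\in\cH_B$, the natural map
$$\Hom_{\cH_B}(X,B)\to\Hom_\cM(X\otimes_BL,L)$$
is bijective.
\end{lemma}

\begin{proof}
We have $\Hom_\mg(E,B)=\Hom_U(L,E^*\otimes L)$. This space is finite-dimensional, because $E^*\otimes L$ is Noetherian and $\End_UL=\C$. A locally finite bimodule with finite multiplicities and with central characters on both sides has finite length \cite[Chapter 6]{Ja}. So $B$ is a Harish-Chandra bimodule, and $\Var B=\bO$.

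The ring $B$ is Noetherian, and it is prime because $L$ is a faithful simple module. Hence a nonzero ideal $I\subseteq B$ contains a regular element. Then $B/I$ has smaller Gelfand--Kirillov dimension than $B$, so it is small. By Theorem \ref{losev}, a $Q$-stable ideal of $B_\dagger$ has the form $Y_\dagger=(BYB)_\dagger$ for a subbimodule $Y\subseteq B$. So it is $0$ or $B_\dagger$, and $B$ is simple.

Let $Y$ be a Harish-Chandra bimodule. Then $Y\otimes_UL$ is a quotient of some $E\otimes L$, so it has no nonzero small quotient. Therefore
$$\Hom_\cM(Y\otimes_UL,L)=\Hom_U(Y\otimes_UL,L)=\Hom_{U\text{-}U}(Y,B).$$
In particular, $\Hom_{U\text{-}U}(-,B)$ inverts all maps with small kernel and cokernel. So the last space equals $\Hom_\cH(Y,B)$ when $\Var Y\subseteq\bO$. This proves the claim for $X=Y\otimes_UB$. Every $X$ has a presentation by such modules, and both sides are left exact in $X$.
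\end{proof}

Choose a simple $B_\dagger$-module $V_L$, and define $H$ and $\hH$ as in Subsection \ref{equivariant}.

\begin{proof}[Proof of Theorem \ref{main}]
We show that $\Theta=-\otimes_BL$ is an equivalence $\cH_B\to\langle L\rangle$. It is exact by Lemma \ref{dual}. For $X,X'\in\cH_B$, put $Y=X'^\vee\otimes_UX$. Then
$$\begin{aligned}
\Hom_\cM(\Theta X,\Theta X')&\cong\Hom_{{}_B\cM}(Y\otimes_BL,L)\\
&\cong\Hom_{{}_B\cH_B}(Y,B)\cong\Hom_{\cH_B}(X,X').
\end{aligned}$$
The first and last steps are adjunctions. The middle step is Lemma \ref{B} for $Y$; the same lemma for $B\otimes_UY$ shows that left $B$-linearity corresponds on the two sides. So $\Theta$ is fully faithful.

Let $X\in\cH_B$ be simple. The socle of the left $W$-module $X_\dagger$ is stable under $Q$ and under the right action of $B_\dagger$. So $X_\dagger$ is semisimple as a left $W$-module. By Theorem \ref{decomposition}(4), $L$ is a direct summand of $V\boxtimes M$ with $V$ and $M$ simple. Hence $X\otimes_UL$ is a direct summand of $(X_\dagger\otimes_WV)\boxtimes M$. The $W$-module $X_\dagger\otimes_WV$ is semisimple, so $X\otimes_UL$ is semisimple by Theorem \ref{decomposition}(3). Its quotient $\Theta X$ is then semisimple with endomorphism algebra $\C$, so it is simple.

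By Lemma \ref{closed}, the image of $\Theta$ is closed under subquotients. Every object of $\cH_B$ is a quotient of some $E\otimes B$, and $\Theta(E\otimes B)=E\otimes L$. So the image is $\langle L\rangle$. By Lemma \ref{psi},
$$F_L=\Psi\Theta^{-1}:\langle L\rangle\to\langle V_L\rangle^{\hH}$$
is an equivalence. It takes $L$ to $V_L$, which is therefore simple. It takes $Y\otimes_U-$ to $Y_\dagger\otimes_W-$ for every Harish-Chandra bimodule $Y$, compatibly with tensor products of bimodules.
\end{proof}

\begin{corollary}\label{socle}
Let $L$ be any simple $\mg$-module.
\begin{enumerate}
\item The socle of $E\otimes L$ is essential and has finite length.
\item $\End_U(E\otimes L)\cong\End_W(E\circledast V_L)^H$.
\item If $L'$ is a simple subquotient of $E\otimes L$ with $\Var L'=\Var L$, then $L'$ is both a quotient and a submodule of some $E'\otimes L$, and $\langle L'\rangle=\langle L\rangle$.
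\end{enumerate}
\end{corollary}

\begin{proof}
A nonzero submodule of $E\otimes L$ is not small, and it has finite length in $\cM$. So it has a submodule which is simple in $\cM$. The latter contains a simple module by Lemma \ref{small}(2). This proves (1), and (2) follows from Lemma \ref{small}(3).

In (3), $\Theta^{-1}L'$ is a quotient of some $E_1\otimes B$. So $L'$ is a quotient of the module $E_1\otimes L$, by Lemma \ref{small}(3). Then $L$ embeds in $E_1^*\otimes L'$, and $\langle L'\rangle=\langle L\rangle$. By symmetry, $L'$ embeds in some $E_2\otimes L$. Take $E'=E_1\oplus E_2$.
\end{proof}

So the simple $\mg$-modules fall into disjoint classes, which we call \emph{cells}. The cell of $L$ consists of the simple objects of $\langle L\rangle$.

\subsection{Generalized Verma modules}

Let $\mathfrak a$ be a semisimple Lie algebra, and let $\mathfrak p=\mg\oplus\mathfrak z\oplus\mn$ be a parabolic subalgebra. Here $\mathfrak z$ is the center of the Levi factor and $\mn$ is the nilradical. Let $\mn_-$ be the opposite nilradical. For a $\mg$-module $M$ and $\zeta\in\mathfrak z^*$, put
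$$\Delta(M,\zeta)=U(\mathfrak a)\otimes_{U(\mathfrak p)}(M\otimes\C_\zeta).$$
Let $S(M,\zeta)$ be its quotient by the largest submodule which meets $M$ trivially. This quotient is simple if $M$ is. The multiplicity $[P:S]$ of a simple module $S$ is the largest number of times it occurs as a factor in a finite filtration of $P$. The \emph{rough structure} of $\Delta(L,\zeta)$ consists of the multiplicities of the modules $S(L',\zeta')$ with $\Var L'=\Var L$, compare \cite{KM,MS}.

Let $M(\lambda)$ be a projective Verma module over $\mg$ with the central character of $L$, and put $\cL_\lambda=\cL(M(\lambda),-)$. On category $\mathcal O$, this functor is exact, commutes with $E\otimes-$, and takes simple modules to simple bimodules or zero. Every simple Harish-Chandra bimodule with this right central character is so obtained, see \cite{BG} and \cite[Chapter 6]{Ja}.

Since $A$ is a simple object of $\cH$, there is a simple highest weight module $L_0$ with $\cL_\lambda L_0\cong A$ in $\cH$. The module $\Delta(L_0,\zeta)$ lies in category $\mathcal O$ for $\mathfrak a$. Let
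$$S(L_1,\zeta_1),\dots,S(L_r,\zeta_r)$$
be its composition factors, listed with repetitions. They are known from Kazhdan--Lusztig theory.

\begin{theorem}\label{verma}
Let $L$ be any simple $\mg$-module.
\begin{enumerate}
\item Whether $\Delta(L,\zeta)$ is simple depends only on $\Ann L$ and $\zeta$.
\item Let $L'$ be simple with $\Var L'=\Var L$. If $L'$ lies in the cell of $L$, then
$$[\Delta(L,\zeta):S(L',\zeta')]=\sum_{i:\ \zeta_i=\zeta'}\big[(\cL_\lambda L_i)_\dagger\otimes_WV_L:F_L(L')\big].$$
Otherwise this multiplicity is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
The $\mathfrak z$-weight space $S(M,\zeta)_{\zeta-\beta}$ is the image of the Shapovalov map
$$s_\beta(M):U(\mn_-)_{-\beta}\otimes M\to U(\mn)_\beta^*\otimes M.$$
This map is obtained by applying $-\otimes_UM$ to the bimodule map $s_\beta(U)$.

(1) The module $\Delta(L,\zeta)$ is simple if and only if all $s_\beta(L)$ are injective. By Lemma \ref{small}(3), this can be tested in $\cM$. Let $K_\beta\in\cH_A$ be the kernel of $s_\beta(A)$. By Lemma \ref{dual}, the kernel of $s_\beta(L)$ in $\cM$ is $K_\beta\otimes_UL=\Theta(K_\beta\otimes_UB)$. As $A$ is a direct summand of $B$ in $\cH$, this vanishes if and only if $K_\beta=0$. That condition involves only $J$ and $\zeta$.

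(2) All $\mathfrak z$-weight spaces of $\Delta(L,\zeta)$ lie in $\langle L\rangle$, which gives the last assertion. For a subquotient $P$ of $\Delta(L,\zeta)$, put $\ch P=\sum_\eta[P_\eta]e^\eta$, with coefficients in the Grothendieck group of $\langle L\rangle$. The characters of the $S(L',\zeta')$, for $L'$ in the cell of $L$, are unitriangular for the order on $\mathfrak z^*$ defined by $\mn$. We claim that
\begin{equation}\label{char}
\ch P=\sum_{L',\zeta'}[P:S(L',\zeta')]\ch S(L',\zeta').
\end{equation}

Fix $\zeta'$, and let $\ell(P)$ be the total length in $\cM$ of the $P_\eta$ with $\eta\geq\zeta'$. It is finite by Theorem \ref{main}. If $\ell(P)>0$, choose a maximal $\eta\geq\zeta'$ such that $P_\eta$ is not small. The submodule generated by the higher weight spaces has a small $\eta$-weight space. In the quotient by this submodule, the $\eta$-weight space is killed by $\mn$ and is not small. So $P$ has a subquotient $S(L'',\eta)$ with $L''$ in the cell of $L$. By induction on $\ell$, any finite filtration of $P$ can be refined until each factor is of this form or has $\ell=0$. This proves (\ref{char}).

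The functor $\Xi=\cL_\lambda(-)\otimes_UL$ takes subquotients of the modules $E\otimes L_0$ to $\langle L\rangle$. It is exact there by Lemma \ref{dual} applied to $A$. It commutes with the maps $s_\beta$, and $\Xi L_0\cong L$. Applying it to the weight spaces of a composition series of $\Delta(L_0,\zeta)$, we get
$$\ch\Delta(L,\zeta)=\sum_{i=1}^r\ch S(\Xi L_i,\zeta_i).$$
The bimodule $(\cL_\lambda L_i)_\dagger$ is simple in $\cB$ or zero, so it is semisimple as a left $W$-module. Hence $F_L(\Xi L_i)=(\cL_\lambda L_i)_\dagger\otimes_WV_L$ is semisimple over $W$. Averaging over $H/Q^\circ$ shows that it is semisimple as an equivariant module. So $\Xi L_i$ is semisimple in $\cM$, and
$$\ch S(\Xi L_i,\zeta_i)=\sum_{L'}[F_L(\Xi L_i):F_L(L')]\ch S(L',\zeta_i).$$
Comparing with (\ref{char}) gives the formula.
\end{proof}

By Duflo's theorem, every primitive ideal is the annihilator of a simple highest weight module. So (1) reduces the simplicity of every generalized Verma module to category $\mathcal O$.

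\subsection{Lie superalgebras}

Let $U\to\tU$ be an algebra homomorphism which makes $\tU$ a Harish-Chandra bimodule. Then $\tU_\dagger$ is an algebra with a $Q$-action and an equivariant homomorphism from $W$. The main example is $\tU=U(\mathfrak s)\rtimes\Z/2\Z$, where $\mathfrak s$ is a finite-dimensional Lie superalgebra with even part $\mg$. In that case $\tU$-modules are $\mathfrak s$-supermodules. This covers $\mathfrak{osp}(m|2n)$ for $m\neq2$, and also $D(2,1;\alpha)$, $F(4)$ and $G(3)$.

\begin{theorem}\label{super}
Every simple $\tU$-module contains a simple $\mg$-submodule, and all its simple $\mg$-submodules lie in one cell. The simple $\tU$-modules attached to the cell of $L$ are in bijection with the simple $\hH$-equivariant $\tU_\dagger$-modules whose underlying equivariant $W$-module lies in $\langle V_L\rangle^{\hH}$.
\end{theorem}

\begin{proof}
A simple $\tU$-module $P$ is finitely generated over $U$, so it has a simple quotient $L$ over $U$. A bimodule surjection $E\otimes U\to\tU$ gives embeddings
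$$P\hookrightarrow\Hom_U(\tU,L)\hookrightarrow E^*\otimes L.$$
So the first assertion follows from Corollary \ref{socle}. As $F_L$ respects the action of bimodules, it remains to identify the modules $P$ with the simple $\tU$-module objects in $\langle L\rangle$.

Let $P$ be any finitely generated $\tU$-module with $\Var P\subseteq\bO$, and take a $\tU$-stable subobject of $P$ in $\cM$. Let $K$ be the largest $U$-submodule representing it. Then $\tU K$ represents the same subobject, so $K$ is a $\tU$-submodule. It follows that simple modules give simple module objects. Applying the same observation to the graph of an isomorphism, we see that nonisomorphic simple modules give nonisomorphic objects.

Conversely, a simple module object $N$ is a quotient of $\tU\otimes_UN$. By the observation, it is represented by a $\tU$-module $P$ with no nonzero small $U$-submodule. Every nonzero $\tU$-submodule of $P$ has a small quotient, so it contains $P^\circ$. Hence $\tU P^\circ$ is a simple module representing $N$.
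\end{proof}

\section{Complete reducibility of finite-dimensional modules over $W(\mg,e)$}

In this section, we prove Theorem \ref{weyl}. We assume that $\mg$ is simple, with Cartan subalgebra $\mh$, root system $\Phi$ and Weyl group $\bW$. The modules $M(\lambda)$ and $L(\lambda)$ have highest weight $\lambda-\rho$, and $Z=\C[\mh^*]^{\bW}$.

\subsection{A criterion}

Let $\Phi_\lambda$ and $\bW_\lambda$ be the integral root system and integral Weyl group of $\lambda$. The coroot systems $\Phi_\lambda^\vee$ are exactly the pseudo-Levi subsystems of $\Phi^\vee$. Let $\lambda$ be regular and dominant for $\Phi_\lambda$. We use two groups of known facts.

(i) The primitive ideals with central character $\lambda$ are the $\Ann L(w\lambda)$ with $w\in\bW_\lambda$. Each determines a special representation $\sigma$ of $\bW_\lambda$, and all special representations occur. We have $\sigma=\sgn$ exactly when $w=1$, that is, for the unique maximal ideal. The truncated induction $j_{\bW_\lambda}^{\bW}\sigma$ is the Springer representation of the dense orbit in $\Var L(w\lambda)$. See \cite{BV,Jo} and \cite[Chapter 14]{Ja}.

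(ii) Let $\mu$ be dominant and singular, with $\mu-\lambda$ integral. The translation functor $T_\lambda^\mu$ takes $L(w\lambda)$ to $L(w\mu)$ or to zero, and each $L(w\mu)$ comes from exactly one $L(w'\lambda)$. It kills $L(\lambda)$, while each $L(w\lambda)$ with $w\neq1$ survives for some $\mu$. The functor $T_\lambda^\mu T_\mu^\lambda$ multiplies characters by the order of the stabilizer of $\mu$. For each simple root $\alpha$ of $\Phi_\lambda$, there is such a $\mu$ with stabilizer $\{1,s_\alpha\}$. See \cite[Chapters 2 and 4]{Ja}.

We call $(\Phi_\lambda,\sigma)$ a \emph{pair for} $\OO$ if $\sigma$ is special and $j_{\bW_\lambda}^{\bW}\sigma$ is the Springer representation of $\OO$. Every orbit has a pair, since every orbit closure is the variety of a primitive ideal \cite{L1}.

An orbit is \emph{rigid} if it is not induced from a proper Levi subalgebra. For a rigid orbit, all pairs have $\Phi_\lambda$ of full rank. Otherwise $\Phi_\lambda$ lies in the root system of a proper Levi subalgebra. Then (i), applied to that subalgebra, together with \cite{LS} shows that $\OO$ is induced.

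\begin{proposition}\label{criterion}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] All finite-dimensional $W$-modules are completely reducible.
\item[(b)] $\OO$ is rigid, and $E\otimes L$ is completely reducible for all $E$ and all simple $L$ with $\Var L=\bO$.
\item[(c)] $\OO$ is rigid, and $\sigma=\sgn$ in every pair for $\OO$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). If $\OO$ is induced, then the largest commutative quotient of $W$ has positive Krull dimension. This is Theorem 1.2 in \cite{Pr3}, combined with the existence of one-dimensional modules \cite{Pr5}. It contradicts (a), so $\OO$ is rigid.

By (a) and averaging over $H/Q^\circ$, the category $\langle V_L\rangle^{\hH}$ is semisimple. By Theorem \ref{main}, $E\otimes L$ is semisimple in $\cM$. By Lemma \ref{small}, its quotient by the socle is small, and hence zero.

(b)$\Rightarrow$(c). Suppose that a pair has $\sigma\neq\sgn$. By (i) and (ii), there is a simple module $L=L(w\mu)$ with $\mu$ singular and $\Var L=\bO$. By (ii) and adjunction, $T_\mu^\lambda L$ has a simple socle. It is not simple, because $T_\lambda^\mu T_\mu^\lambda L$ has length at least two. It is a direct summand of some $E\otimes L$, which contradicts (b).

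(c)$\Rightarrow$(a). Let $J$ be primitive with $\Var U/J=\bO$. By (i) and (ii), $J$ is the maximal ideal $\Ann L(\lambda)$ for a regular dominant $\lambda$, and $\Phi_\lambda$ has full rank. Put $\mm=J\cap Z$. We claim that $J^2=J$.

All composition factors of $M(\lambda)/J^2M(\lambda)$ are killed by $J$, so this module is $L(\lambda)$. Ideals of $U/\mm U$ are determined by their products with $M(\lambda)$ \cite{BG}. Hence $J=J^2+\mm U$, and it remains to show that $\mm\subseteq J^2$.

Let $\delta:U\to\End E\otimes U$ be the diagonal homomorphism. For $z\in Z$, put $t_z=(\mathrm{tr}\otimes1)\delta(z)\in Z$. Let $\pi$ be the product of the positive coroots. Computing the trace of $z$ on $E\otimes L(\nu)$, for large dominant integral $\nu$, gives the polynomial identity
\begin{equation}\label{trace}
\pi(\nu)\,t_z(\nu)=\sum_\beta\dim E_\beta\cdot z(\nu+\beta)\,\pi(\nu+\beta).
\end{equation}

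Fix a simple root $\alpha$ of $\Phi_\lambda$, and take $\mu$ with stabilizer $\{1,s_\alpha\}$ as in (ii). Let $E$ be simple with extreme weight $\mu-\lambda$. This is the only weight $\beta$ of $E$ with $\lambda+\beta\in\bW\mu$, by the usual lemma on translation functors. Choose $z_0\in Z$ which equals $1$ at $\mu$ and vanishes at all the other points $\lambda+\beta$.

Since $T_\lambda^\mu L(\lambda)=0$, a power of $z_0$ kills $E\otimes L(\lambda)$. So $\delta(z)\in\End E\otimes J^2$ for $z=z_0^k$ with $k\geq2$ large, and therefore $t_z\in J^2$. In (\ref{trace}), all terms with $\beta\neq\mu-\lambda$ vanish to order at least two at $\nu=\lambda$. The remaining term vanishes at $\lambda$, and its differential is a nonzero multiple of $\alpha^\vee$.

These coroots span $\mh$, and $\mh^*\to\mh^*/\bW$ is \'etale at $\lambda$. So the elements $t_z$ obtained in this way span $\mm/\mm^2$. As $\mm^2\subseteq J^2$, we get $\mm\subseteq J^2$, which proves the claim.

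Two different ideals $J,J'$ of this kind have different central characters. So $JJ'=J\cap J'$ holds whether or not $J=J'$. An extension of simple $W$-modules belonging to $J$ and $J'$ is therefore killed by $J_\dagger\cap J'_\dagger$. The quotient of $W$ by this ideal is semisimple, so the extension splits.
\end{proof}

\begin{remark}\rm
That an integral root system of full rank rules out self-extensions is an idea of Gorelik and Kac \cite{GK}. Arakawa and van Ekeren \cite{AE} proved a related semisimplicity result for the Zhu algebras of exceptional affine $W$-algebras.
\end{remark}

\subsection{Proof of Theorem \ref{weyl}}

By Proposition \ref{criterion}, we have to find the rigid orbits all of whose pairs have $\sigma=\sgn$. Only subsystems of full rank need be considered. We use the lists of rigid orbits in \cite{CM,Pr5}, and the descriptions of special representations and of the Springer correspondence in \cite{Lu,Ca,CM}. In type $A$, only the zero orbit is rigid.

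\medskip\noindent
{\bf Classical types.} Label the irreducible representations of $\bW(B_n)$ by bipartitions $(\alpha;\beta)$, with $\sgn=(\emptyset;1^n)$. Label a special or Springer representation of $\bW(D_n)$ by its truncated induction to $\bW(B_n)$, so that its sign representation becomes $(1^n;\emptyset)$. The special representations are given by
$$\alpha_i+1\geq\beta_i\geq\alpha_{i+1}\ \ (\text{types }B,C),\qquad \alpha_i\geq\beta_i\geq\alpha_{i+1}-1\ \ (\text{type }D).$$
Truncated induction from a product of two such groups adds the bipartitions row by row. Below $a+b=n$, and factors $D_1$ are excluded.

(1) For $\mathfrak{so}_{2n+1}$, we have $\Phi_\lambda=B_a+B_b$ with $a\geq b$. The sign representation gives $(\emptyset;2^b1^{a-b})$. This is the Springer representation of the rigid orbit $(2^{2b},1^{2n+1-4b})$. A special representation of type $B$ with $\alpha=\emptyset$ is the sign representation. So all pairs for this orbit have $\sigma=\sgn$.

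(2) For $\mathfrak{sp}_{2n}$, we have $\Phi_\lambda=C_a+D_b$, and the sign representation gives $(1^b;1^a)$. Suppose that $a,b>0$. This bipartition is special for $C_n$ if $a\geq b-1$, and special for $D_n$ if $b\geq a$. In neither case is it the sign representation, so (c) fails. For $b=0$ we get the zero orbit. For $a=0$ we get $(1^n;\emptyset)$, which corresponds to the minimal orbit. This orbit is rigid. Its bipartition is not special for $C_n$, and it is not a row-wise sum of two nonempty bipartitions. So (c) holds.

(3) For $\mathfrak{so}_{2n}$, we have $\Phi_\lambda=D_a+D_b$ with $a\geq b$. Apart from the zero orbit, the sign representations give $(2^b1^{a-b};\emptyset)$ with $b\geq2$. This corresponds to the rigid orbit $(3,2^{2b-2},1^{2n+1-4b})$. A bipartition $(\alpha;\emptyset)$ is special of type $D$ only if $\alpha$ is a hook. The partition $2^b1^{a-b}$ is not a hook. If it is the sum of two nonempty hooks, then both are columns. So (c) holds.

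\medskip\noindent
{\bf Exceptional types.} Let $(\Phi_\lambda,\sigma)$ be a pair for a rigid orbit $\OO$. In the Lie algebra with root system $\Phi_\lambda^\vee$, the special orbit of $\sigma$ is the Spaltenstein dual $d(u)$ of some orbit $u$. If $u$ met a proper Levi subalgebra, then $\sigma$ would be the truncated induction of a special representation of a proper parabolic subgroup. That would give a pair of smaller rank. So $u$ is distinguished. Moreover
$$\dim\OO=|\Phi|-|\Phi_\lambda|+\dim d(u),$$
and $\sigma=\sgn$ exactly when $u$ is regular.

The following table lists these numbers for all $\Phi_\lambda^\vee$ of full rank and all distinguished $u$. The values for regular $u$ are in bold.

{\small
$$\begin{array}{c|l}
G_2 & G_2:\mathbf0,10;\quad A_2:\mathbf6;\quad 2A_1:\mathbf8\\ \hline
F_4 & F_4:\mathbf0,22,28,40;\quad B_4:\mathbf{16},36;\quad C_3+A_1:\mathbf{28},38;\\
 & A_3+A_1:\mathbf{34};\quad 2A_2:\mathbf{36}\\ \hline
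E_6 & E_6:\mathbf0,22,42;\quad A_5+A_1:\mathbf{40};\quad 3A_2:\mathbf{54}\\ \hline
E_7 & E_7:\mathbf0,34,52,66,82,94;\quad D_6+A_1:\mathbf{64},82,92;\\
 & A_7:\mathbf{70};\quad A_5+A_2:\mathbf{90};\quad 2A_3+A_1:\mathbf{100}\\ \hline
E_8 & E_8:\mathbf0,58,92,114,136,146,156,166,176,184,208;\\
 & E_7+A_1:\mathbf{112},146,164,178,194,206;\\
 & D_8:\mathbf{128},154,172,182,204;\quad E_6+A_2:\mathbf{162},184,204;\\
 & A_8:\mathbf{168};\quad A_7+A_1:\mathbf{182};\quad D_5+A_3:\mathbf{188},202;\\
 & 2A_4:\mathbf{200};\quad A_5+A_2+A_1:\mathbf{202}
\end{array}$$}

A rigid orbit fails (c) if its dimension does not occur in bold. It satisfies (c) if its dimension occurs only in bold. There is no rigid orbit of dimension $100$ in $E_7$. This accounts for all exceptional orbits in Theorem \ref{weyl} except $\tilde A_2+A_1$ in $F_4$ and $A_5+A_1$ in $E_8$. It leaves four dimensions to examine.

There is only one orbit of dimension $28$ in $F_4$, and only one of dimension $182$ in $E_8$. Each has a pair with $\sigma\neq\sgn$, so each fails (c). The other two cases are read off from the tables of truncated induction in \cite{So}.
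\begin{itemize}
\item In $F_4$, the only rigid orbit of dimension $36$ is $\tilde A_2+A_1$. The pair coming from $B_4$ gives the orbit $B_2$. So $\tilde A_2+A_1$ satisfies (c).
\item In $E_8$, the orbits of dimension $202$ are $A_5+A_1$ and $D_5(a_1)+A_2$, and both are rigid. The pair coming from $D_5+A_3$ gives $D_5(a_1)+A_2$. So only $A_5+A_1$ satisfies (c).
\end{itemize}
This proves the classification. The last assertion of Theorem \ref{weyl} is Proposition \ref{criterion}(b). \qed

\end{document}
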